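# Beating factor 2 for directed diameter: the exponent is 4/3

Claude

*Autonomous unpublished manuscript*

**Abstract.** The diameter of a graph with $m$ edges can be 2-approximated in near-linear time. In undirected graphs, factor 2 can be beaten (up to a small additive error) in time $m^{1+\delta}$ for every $\delta>0$. For directed graphs, the best algorithms beating factor 2 had exponent above 1.42, while the known lower bounds tended to exponent 1.

We close this gap. We give a deterministic combinatorial $(2-\varepsilon)$-approximation for weighted directed graphs in time $\tilde O(m^{4/3+\varepsilon})$. We also prove that, for every $\varepsilon>0$, a $(2-\varepsilon)$-approximation needs time $m^{4/3-o(1)}$, even in sparse unweighted directed graphs. The lower bound assumes the All-Nodes $k$-Cycle hypothesis of Abboud, Dalirrooyfard, Li and Vassilevska Williams. Under that hypothesis, directed diameter is polynomially harder to approximate than undirected diameter.

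## 1. Introduction

Let $G$ be a strongly connected directed graph with $m$ edges and integer weights in $[0,W]$. Its diameter is $D=\max_{s,t}d(s,t)$. An *$\alpha$-approximation* is a number in $[D/\alpha,D]$. The notation $\tilde O$ hides factors polylogarithmic in $m$ and $W$.

Shortest-path searches to and from one vertex give a 2-approximation in time $\tilde O(m)$. We ask how much it costs to do any better.

### Previous work

**Algorithms.** A 3/2-approximation takes time $\tilde O(m^{3/2})$ [ACIM99, RV13, CLRSTV14]. For undirected graphs and every $j$, Cairo, Grossi and Rizzi [CGR16] obtain ratio $2-2^{-j}$, with additive error at most $W$, in time $\tilde O(m^{1+1/(j+1)})$. Their scheme was recently derandomized [KRQV26].

Rubinstein and Vassilevska Williams [RV19] asked whether factor 2 can be beaten in directed graphs in time $O(m^{3/2-\delta})$. Abboud, Dalirrooyfard, Li and Vassilevska Williams [ADLV23] showed that it can, using fast matrix multiplication. Their exponent is $1+\frac{\omega+1}{\omega+5}$ at ratio 7/4 and decreases to $1+\frac{2}{7-\omega}$ as the ratio tends to 2. It stays above 7/5 even if $\omega=2$. They left open whether a combinatorial algorithm can beat exponent 3/2.

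**Lower bounds.** Building on [RV13, BRSVW18, Bon21], Li [Li21] and Dalirrooyfard and Wein [DW21] proved that any ratio below $2-1/j$ needs time $m^{1+1/(j-1)-o(1)}$. The same bound holds for undirected graphs [DLV21], so it does not distinguish the two settings. These results were stated under SETH, whose refutation was announced in 2026. They remain valid under the $k$-Orthogonal Vectors ($k$-OV) hypothesis; see [Chu26] for the status of both.

Li also gave nondeterministic and co-nondeterministic algorithms for unweighted directed graphs with ratio $2-1/j+\varepsilon$ and time $\tilde O(m^{1+1/j})$. This left a dichotomy: either ordinary algorithms achieve the same tradeoff, or better lower bounds need a different kind of hypothesis. Whether directed diameter is "truly harder" than undirected diameter is identified in [ADLV23] as the main open question for directed graphs.

### Results

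**Theorem 1.** For every integer $j\ge1$, a deterministic algorithm computes a $\left(2-\frac1{2j}\right)$-approximation of the diameter of a weighted directed graph in time
$$\tilde O\!\left(j\cdot m^{\frac43+\frac1{9j-3}}\right).$$
It does not use matrix multiplication.

Already $j=2$ gives ratio 7/4 in time $\tilde O(m^{7/5})$, which improves on every algorithm of [ADLV23].

In the **All-Nodes $k$-Cycle** problem, the input is a directed graph with parts $V_1,\dots,V_k$ in which every edge goes from some $V_i$ to $V_{i+1\bmod k}$. The question is whether every vertex of $V_1$ lies on a $k$-cycle. The size $N$ of an instance is its number of vertices plus edges. One search per vertex solves the problem in time $O(N^2)$.

**Hypothesis** ([ADLV23, Hypothesis 1.3])**.** There is no $\delta>0$ such that All-Nodes $k$-Cycle on sparse graphs can be solved in time $O(N^{2-\delta})$ for every fixed $k\ge3$.

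**Theorem 2.** Given an All-Nodes $k$-Cycle instance of size $N$ and an integer $L\ge2$, one can construct in time $O(LN^{3/2})$ an unweighted, strongly connected directed graph with $\Theta(LN^{3/2})$ vertices and edges. Its diameter is

- at most $2L+k+2$ if every vertex of $V_1$ lies on a $k$-cycle;
- at least $4L$ otherwise.

**Corollary 3.** Fix $\varepsilon\in(0,1/2]$.

1. A $(2-\varepsilon)$-approximation of directed diameter can be computed in time $\tilde O(m^{4/3+\varepsilon})$.
2. Suppose one can be computed on sparse unweighted directed graphs in time $O(m^\gamma)$, where $\gamma\ge1$, even with a constant additive error. Then All-Nodes $k$-Cycle can be solved in time $O(N^{3\gamma/2})$ for every fixed $k$. Under the Hypothesis, therefore, $\gamma\ge4/3$.

*Proof.* For part 1, take $j=\lfloor 1/(2\varepsilon)\rfloor$. Then $1/(2j)\ge\varepsilon$ and $9j-3\ge 2j+2>1/\varepsilon$.

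For part 2, let $c$ be the additive error and take $L=\lceil (k+2+c)/\varepsilon\rceil$. Then $4L/(2-\varepsilon)-c>2L+k+2$, so the estimate distinguishes the two cases of Theorem 2. ∎

The table compares running-time exponents. The column for [ADLV23] uses the recently announced bound $\omega\le9/4$ [OAI26].

| Ratio | Upper bound, [ADLV23] | **New upper bound** | Lower bound from $k$-OV | **New lower bound** |
|---|---|---|---|---|
| 7/4 | 1.449 | **1.4** | 1.25 | **4/3** |
| 15/8 | 1.435 | **1.364** | 1.125 | **4/3** |
| tending to 2 | 1.422 | **4/3** | 1 | **4/3** |

Under the Hypothesis, there are three consequences.

- The optimal exponent tends to exactly 4/3 as the ratio increases to 2, and drops to 1 at ratio 2.
- Directed diameter is harder than undirected diameter. In unweighted graphs, ratio 15/8 with additive error 1 takes time $\tilde O(m^{5/4})$ in the undirected case, but needs $m^{4/3-o(1)}$ in the directed case.
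- For $j\ge4$, no algorithm achieves Li's nondeterministic tradeoff.

Theorems 1 and 2 are themselves unconditional. The separation also needs much less than the full Hypothesis. If All-Nodes $k$-Cycle needs time $N^{\beta-o(1)}$ for some fixed $k$ and some $\beta>3/2$, then every ratio below 2 needs time $m^{2\beta/3-o(1)}$. Section 4 proves a partial converse.

## 2. The algorithm

### 2.1 Standard tools

Replace each vertex by a zero-weight directed cycle with one node for each incident edge, and attach each original edge to its two nodes. This preserves distances and the diameter. The new graph has $n=2m$ vertices, and all in-degrees and out-degrees are at most 2. Write
$$B^{\rm out}(v,r)=\{u:d(v,u)\le r\},\qquad B^{\rm in}(v,r)=\{u:d(u,v)\le r\}.$$

We use two routines, for a threshold $1\le\theta\le n$.

- **Truncated search.** In time $\tilde O(\theta)$, Dijkstra's algorithm either finds $\lceil\theta\rceil$ vertices of a given ball, or finds that the ball has fewer than $\theta$ vertices and lists them with their distances.
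- **Greedy hitting set.** Given $b\le n$ sets of $\lceil\theta\rceil$ vertices each, the greedy algorithm finds $O((n/\theta)\log n)$ vertices meeting all of them, in time $\tilde O(n+b\theta)$.

To hit balls with at least $\theta$ vertices, we apply the second routine to the output of the first.

### 2.2 A threshold test

Fix an integer $R\ge0$ and put $\rho=R/(2j)$. We give a test with this guarantee:

> If the test rejects, then $D>R$. If it accepts, then $D\le 2R-\rho$.

Set
$$g=n^{1/(3j-1)},\qquad q=g^{j},\qquad \theta_i=g^{\,j+i-1}\quad(1\le i\le j).$$
Thus $\theta_1=q$, $\theta_j=n/q$ and $n/q^2=g^{j-1}$.

To **probe** a vertex means to compute all distances from it and to it, and to reject if one exceeds $R$. A probe costs $\tilde O(n)$.

**Step 1.** Run truncated searches with threshold $q$ on all balls $B^{\rm out}(v,\rho)$ and $B^{\rm in}(v,\rho)$.

If some ball has fewer than $q$ vertices, choose one such ball. Probe its vertices and all their neighbors, and accept if no probe rejects.

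Otherwise compute a set $X$ hitting all the out-balls and a set $Y_1$ hitting all the in-balls. Both have size $\tilde O(n/q)$.

**Step 2.** For $x\in X$, let $P(x)=B^{\rm out}(x,R-2\rho)$.

- (a) Compute a hitting set for the balls $P(x)$ that have at least $n/q$ vertices. Probe its vertices and discard these $x$. All other balls $P(x)$ are now known explicitly.
- (b) Go through the vertices $v$ in any order. If $v\in P(x)$ for at least $|X|/q$ undiscarded $x$, probe $v$ and discard all those $x$. Here $|X|$ is the original size of $X$.

Let $X'$ be the set of undiscarded vertices. For each $v$, store the list
$$\Lambda(v)=\{(x,d(x,v)) : x\in X',\ v\in P(x)\}.$$
By (b), every list has fewer than $|X|/q=\tilde O(g^{j-1})$ entries.

**Step 3.** For $i=1,\dots,j-1$, do the following. For $y\in Y_i$, let $Q(y)=B^{\rm in}(y,2\rho)$. Call $y$ *light at level $i$* if $|Q(y)|<\theta_{i+1}$.

- (a) For each light $y$, check that $d(x,y)\le R$ for all $x\in X'$, using Lemma 4 below. Reject if the check fails.
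- (b) Compute a set $Y_{i+1}$ of size $\tilde O(n/\theta_{i+1})$ that hits $Q(y)$ for all other $y\in Y_i$.

**Step 4.** Probe every vertex of $Y_j$, and accept if no probe rejects.

Step 1, and the idea of intersecting out-balls with in-balls, come from [ADLV23]. Steps 2(b) and 3 replace their matrix product. Step 2(b) bounds the overlap of the out-balls at every vertex, in the spirit of candidate elimination in [BRSVW18] and cluster-size control in [TZ01]. Step 3 is a form of region growing [AP90] and bounds the total size of the in-balls. With both bounds, we can afford to enumerate all intersections.

**Lemma 4.** If $y$ is light at level $i$, its check in Step 3(a) can be done in time $\tilde O(\theta_{i+1}g^{j-1})$.

*Proof.* For $x\in X'$, we claim that $d(x,y)\le R$ if and only if either $y\in P(x)$, or some edge $(v,v')$ with $v\in P(x)$ and $v'\in Q(y)$ satisfies
$$d(x,v)+w(v,v')+d(v',y)\le R.$$

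The "if" direction is immediate. Conversely, suppose $d(x,y)\le R$ and $y\notin P(x)$. On a shortest path from $x$ to $y$, let $v'$ be the first vertex outside $P(x)$, and let $v$ be its predecessor. Then $d(x,v')>R-2\rho$, so $d(v',y)<2\rho$. The edge $(v,v')$ therefore has the required properties.

So it suffices to scan $\Lambda(y)$, and to scan $\Lambda(v)$ for each of the at most $2|Q(y)|$ edges $(v,v')$ with $v'\in Q(y)$. We mark every $x$ that meets the condition, and then look for an unmarked vertex of $X'$. The scans cost $\tilde O(\theta_{i+1}g^{j-1})$. The final pass costs $O(|X|)=\tilde O(qg^{j-1})$, which is no larger. ∎

**Lemma 5.** The test satisfies its guarantee.

*Proof.* The test rejects only after finding a pair at distance greater than $R$.

Suppose it accepts, and fix vertices $s,t$. Every probed vertex is within distance $R$ of every vertex, in both directions. Hence:

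> $(*)$ If a probed vertex $u$ has $d(s,u)\le R-\rho$ or $d(u,t)\le R-\rho$, then $d(s,t)\le2R-\rho$.

First suppose the test accepts in Step 1, using a ball $B^{\rm out}(v,\rho)$. Since $v$ was probed, $d(v,t)\le R$. If $t$ is in the ball, then $t$ was probed. Otherwise, the first vertex $u$ outside the ball on a shortest path from $v$ to $t$ was probed, and $d(u,t)<R-\rho$. In both cases $(*)$ applies. The case of an in-ball is symmetric, with $s$ in place of $t$.

Now suppose the test accepts in Step 4. Choose $x\in X$ with $d(s,x)\le\rho$. If $x$ was discarded, then $P(x)$ contains a probed vertex $u$. It satisfies $d(s,u)\le R-\rho$, so $(*)$ applies. We may therefore assume $x\in X'$.

Choose $y_1\in Y_1$ with $d(y_1,t)\le\rho$. As long as $i<j$ and $y_i$ is not light at level $i$, choose $y_{i+1}\in Y_{i+1}\cap Q(y_i)$. By induction,
$$d(y_i,t)\le(2i-1)\rho.$$

If the sequence reaches $y_j$, then $y_j$ was probed and $d(y_j,t)\le R-\rho$, so $(*)$ applies. Otherwise it stops at a light $y_i$ with $i\le j-1$. Step 3(a) verified that $d(x,y_i)\le R$, so
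$$d(s,t)\le\rho+R+(2j-3)\rho\le 2R-\rho.\qquad∎$$

**Lemma 6.** The test runs in time $\tilde O(jnq)$.

*Proof.* We first count probes.

- Step 1 makes $O(q)$ probes, since degrees are bounded.
- Step 2(a) makes $\tilde O(q)$ probes.
- Step 2(b) makes at most $q$ probes, since each discards at least $|X|/q$ members of $X$.
- Step 4 makes $\tilde O(n/\theta_j)=\tilde O(q)$ probes.

Together these cost $\tilde O(nq)$. The other work in Step 1 costs $\tilde O(nq)$. The other work in Step 2 costs $\tilde O(n+|X|\cdot n/q)=\tilde O(ng^{j-1})$.

At level $i$ of Step 3 we have $|Y_i|=\tilde O(n/\theta_i)$. The searches and the hitting set therefore cost $\tilde O(n\theta_{i+1}/\theta_i)=\tilde O(ng)$. By Lemma 4, the checks cost
$$\tilde O\!\left(\frac n{\theta_i}\cdot\theta_{i+1}\,g^{j-1}\right)=\tilde O(ng^j)=\tilde O(nq).$$
There are $j-1$ levels. ∎

*Proof of Theorem 1.* Maintain integers $a<b$ such that $a<D\le(2-\frac1{2j})b$, starting with $a=-1$ and $b=nW$. While $b>a+1$, run the test with $R=\lfloor(a+b)/2\rfloor$. Set $a=R$ if it rejects and $b=R$ if it accepts. Lemma 5 preserves the invariant.

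At the end, $b=a+1\le D\le(2-\frac1{2j})b$, and we output $b$. The number of tests is logarithmic, and
$$nq=n^{1+\frac j{3j-1}}=n^{\frac43+\frac1{9j-3}}.\qquad∎$$

## 3. The lower bound

### 3.1 Arranging the queries in a grid

Take an All-Nodes $k$-Cycle instance of size $N$ with $V_1\ne\emptyset$. Split each $v\in V_1$ into a vertex $p_v$ carrying its outgoing edges and a vertex $q_v$ carrying its incoming edges. Call the resulting layered graph $H$. Then $v$ lies on a $k$-cycle exactly when $p_v$ reaches $q_v$ in $H$, and every such path has $k$ edges.

Let $A=\max(2,\lceil\sqrt N\rceil)$. Repeating pairs if necessary, index them as $(p_z,q_z)$ by the cells $z$ of an $A\times A$ grid. Call $z$ **good** if $p_z$ reaches $q_z$, and **bad** otherwise.

A **line** is a row or a column of the grid. A **region** is a line or a single cell $\{z\}$.

The idea is to make one copy of $H$ per line, shared by all the queries on that line. Each cell gets a source and a sink, joined through such a copy. To keep the vertices inside the copies from creating large distances, each line also needs a source and a sink.

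The source of a line containing a bad cell is then close to that cell's source. Its route to that cell's sink must therefore also pass a reachability test. We place this test in the copy belonging to the *crossing* line. Since the two lines meet in one cell, the source enters that copy at only one query.

### 3.2 Construction

**Base vertices.** These are:

- a *source* $s_U$ and a *sink* $t_U$ for every region $U$;
- a copy $H_\ell$ of $H$, including its edges, for every line $\ell$, with $w^\ell$ denoting the copy of $w$;
- a *connector* $c_{\ell,\ell'}$ for every ordered pair of disjoint lines;
- one *hub* $o$.

**Links.** A link $a\Rightarrow b$ is a directed path of $L$ edges from $a$ to $b$, with $L-1$ new inner vertices. Add the following links.

- **(L1)** $s_U\Rightarrow c_{\ell,\ell'}$ whenever $U\subseteq\ell$, and $c_{\ell,\ell'}\Rightarrow t_U$ whenever $U\subseteq\ell'$.
- **(L2)** $s_U\Rightarrow p_z^\ell$ and $q_z^\ell\Rightarrow t_U$ whenever $U\cap\ell=\{z\}$.
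- **(L3)** $s_\ell\Rightarrow o$ and $o\Rightarrow t_\ell$ for every line $\ell$.

**Anchors.** Fix any line $\ell_0$. Assign to every vertex $v$ a source $\sigma(v)$ and a sink $\tau(v)$:

| $v$ | $\sigma(v)$ | $\tau(v)$ |
|---|---|---|
| $s_U$ | $s_U$ | $t_{\ell_0}$ |
| $t_U$ | $s_{\ell_0}$ | $t_U$ |
| $o$ | $s_{\ell_0}$ | $t_{\ell_0}$ |
| $c_{\ell,\ell'}$ | $s_\ell$ | $t_{\ell'}$ |
| $w^\ell$ | $s_\ell$ | $t_\ell$ |
| inner vertex of $a\Rightarrow b$ | $\sigma(a)$ | $\tau(b)$ |

Add the *anchor edges* $v\to\sigma(v)$ and $\tau(v)\to v$ for every $v$, omitting loops. They play the role of the back edges in [Li21, DW21]. This completes the graph $G$.

**Size.** There are $\Theta(A^2)$ connectors, each incident to $\Theta(A)$ links. There are $O(A^2)$ other links. The copies of $H$ have total size $O(AN)=O(A^3)$, and we add at most two anchor edges per vertex. So $G$ has $\Theta(LA^3)=\Theta(LN^{3/2})$ vertices and edges, and it can be built in linear time.

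**Strong connectivity.** Every vertex reaches a source. Every source has a link to some connector $c_{\ell,\ell'}$, and $c_{\ell,\ell'}\to s_\ell\Rightarrow o$. So every vertex reaches $o$. Symmetrically, $o$ reaches every vertex.

### 3.3 If all cells are good, the diameter is small

**Lemma 7.** If every cell is good, then $D\le2L+k+2$.

*Proof.* By the anchor edges, $d(v,v')\le 2+d(\sigma(v),\tau(v'))$. It therefore suffices to show that $d(s_U,t_{U'})\le2L+k$ for all regions $U,U'$.

*Case 1: both regions are lines.* Use $s_U\Rightarrow o\Rightarrow t_{U'}$.

*Case 2: at least one region is a cell, and the regions are disjoint.* Two distinct cells lie in different rows or in different columns. A cell outside a line lies on a parallel line. So there are disjoint lines $\ell\supseteq U$ and $\ell'\supseteq U'$. Use $s_U\Rightarrow c_{\ell,\ell'}\Rightarrow t_{U'}$.

*Case 3: one region is a cell $\{z\}$, and the other contains $z$.* At most one of $U,U'$ is a line. So one of the two lines through $z$, say $\ell$, differs from both regions. Then $U\cap\ell=U'\cap\ell=\{z\}$. Since $z$ is good, there is a path
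$$s_U\Rightarrow p_z^\ell\to\cdots\to q_z^\ell\Rightarrow t_{U'}$$
of length $2L+k$. ∎

### 3.4 If some cell is bad, the diameter is large

**Lemma 8.** If $z^*$ is bad, then $d(s_{\{z^*\}},t_{\{z^*\}})\ge4L$.

*Proof.* We construct a potential $\varphi$ that equals $-2$ at $s_{\{z^*\}}$, equals $2$ at $t_{\{z^*\}}$, and increases by at most $1/L$ along every edge. The lemma follows from these three properties.

For a region $U$, put
$$h(U)=\begin{cases}2&\text{if }U=\{z^*\},\\ 1&\text{if }U\text{ is a line containing }z^*,\\ 0&\text{if }z^*\notin U.\end{cases}$$

On base vertices, define
$$\varphi(s_U)=-h(U),\qquad \varphi(t_U)=h(U),\qquad \varphi(o)=0,\qquad \varphi(c_{\ell,\ell'})=h(\ell')-h(\ell),$$
$$\varphi(w^\ell)=\begin{cases}-h(\ell)&\text{if }p_{z^*}\text{ reaches }w\text{ in }H,\\ +h(\ell)&\text{otherwise.}\end{cases}$$

**Edges inside a copy.** The set of vertices reachable from $p_{z^*}$ is closed under outgoing edges. So $\varphi$ does not increase along any edge of any $H_\ell$.

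**Anchor edges of base vertices.** Each of the first five rows of the anchor table satisfies
$$\varphi(\sigma(v))\le\min\{0,\varphi(v)\},\qquad \max\{0,\varphi(v)\}\le\varphi(\tau(v)).\tag{1}$$
So $\varphi$ does not increase along these edges.

**Endpoints of links.** We claim that every link $a\Rightarrow b$ satisfies
$$\varphi(b)-\varphi(a)\le1.\tag{2}$$

One end of the link is $s_U$ or $t_U$ for some region $U$. The other end has potential in $\{-1,0,1\}$. If $z^*\notin U$, the first end has potential 0, and (2) holds. Suppose instead that $z^*\in U$.

- *Type (L1).* For $s_U\Rightarrow c_{\ell,\ell'}$, we have $z^*\in\ell$ and hence $z^*\notin\ell'$. So $\varphi(c_{\ell,\ell'})=-1$. For $c_{\ell,\ell'}\Rightarrow t_U$, we similarly have $\varphi(c_{\ell,\ell'})=1$. In both cases the increase is $h(U)-1\le1$.
- *Type (L2), with $z^*\in\ell$.* Since $U\cap\ell=\{z\}$, we have $z=z^*$. Thus $\varphi(p_z^\ell)=-1$. Also $\varphi(q_z^\ell)=1$, because $z^*$ is bad. Along either link the increase is $h(U)-1\le1$.
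- *Type (L2), with $z^*\notin\ell$.* The region $U$ contains the distinct cells $z$ and $z^*$, so it is a line and $h(U)=1$. The potential is 0 throughout $H_\ell$, so the increase is 1.
- *Type (L3).* Here $U$ is a line and $\varphi(o)=0$, so the increase is 1.

This proves (2).

**Inner vertices.** For a link $a=v_0,v_1,\dots,v_L=b$, set
$$\varphi(v_i)=\max\left\{\varphi(\sigma(a)),\ \varphi(b)-1+\frac iL\right\}\qquad(0<i<L).$$

By (1) and (2), both terms defining $\varphi(v_1)$ are at most $\varphi(a)+1/L$. Between consecutive inner vertices, the potential increases by at most $1/L$. Finally, $\varphi(v_{L-1})\ge\varphi(b)-1/L$. So the increase along every edge of the link is at most $1/L$.

By (1), we also have
$$\varphi(\sigma(a))\le\varphi(v_i)\le\max\{0,\varphi(b)\}\le\varphi(\tau(b)).$$
Hence $\varphi$ does not increase along the anchor edges $v_i\to\sigma(a)$ and $\tau(b)\to v_i$. This accounts for every edge of $G$. ∎

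Lemmas 7 and 8 prove Theorem 2.

**Remark.** For weighted graphs, make each link a single edge of weight 1 and give all other edges weight 0. The same proof gives diameter at most 2 or at least 4, and $H$ may now be any directed graph. The weighted lower bound therefore needs only a weaker assumption: given $N$ ordered pairs in a directed graph of size $N$, deciding whether all of them are joined by paths takes time $N^{2-o(1)}$.

## 4. A partial converse

All-Nodes $k$-Cycle has linear-time certificates for both answers: a cycle through each vertex of $V_1$, or one such vertex on no $k$-cycle. This is why Theorem 2 is consistent with Li's nondeterministic algorithms.

In fact, for graphs of bounded diameter, All-Nodes $k$-Cycle is the only obstacle to removing the nondeterminism. The following is a constructive version of the argument in [Li21].

**Proposition 9.** Suppose All-Nodes $k$-Cycle can be solved in time $O(N^\beta)$ for every fixed $k$, where $\beta\ge1$. Fix positive integers $R$ and $j$. Then a randomized algorithm distinguishes unweighted directed graphs with $D\le R$ from those with $D>(2-1/j)R$ in time $\tilde O(m^{\beta(1+1/j)})$.

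*Proof.* Apply the degree reduction of Section 2.1, and let $V$ be the new vertex set. For $1\le i<j$, sample a set $Z_i$ of $\Theta(n^{i/j}\log n)$ random vertices. Put $Z_j=V$.

A multi-source search finds $r_i=\max_v d(v,Z_i)$ and a vertex $v_i$ attaining it. Probe each $v_i$. If no probe rejects, then every $r_i\le R$. Also $r_j=0$.

For $1\le i<j$, let $B_i=\{u:d(v_i,u)<r_i\}$. With high probability, $Z_i$ meets the $\lceil n^{1-i/j}\rceil$ nearest vertices out of every vertex. Since $B_i$ misses $Z_i$, it follows that $|B_i|\le n^{1-i/j}$.

Let $T_i$ consist of $v_i$, the set $B_i$ and the out-neighbors of $B_i$. Following a shortest path from $v_i$ until it leaves $B_i$ or ends shows that
$$d(T_i,t)\le R-r_i\quad\text{for every }t.$$
This also holds for $i=0$ if we set $r_0=R$ and $T_0=V$.

Since $r_0-r_j=R$, some $i\in\{0,\dots,j-1\}$ satisfies $r_i-r_{i+1}\ge R/j$. Consider the $\tilde O(n^{1+1/j})$ pairs in $Z_{i+1}\times T_i$. If one has distance greater than $R$, then $D>R$. Otherwise,
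$$D\le r_{i+1}+R+(R-r_i)\le(2-1/j)R.$$

To decide which case holds, map the pairs back to the original unweighted graph. Take $R+1$ layers, each a copy of its vertex set. Join consecutive layers by the original edges and by an edge from each vertex to its next copy. For each pair $(x,y)$, add a vertex to $V_1$, with an edge to $x$ in the first layer and an edge from $y$ in the last. This vertex lies on an $(R+2)$-cycle exactly when $d(x,y)\le R$. The instance has size $\tilde O(m^{1+1/j})$. ∎

Thus, on graphs of bounded diameter, a lower bound $m^{1+\delta}$ that holds for all ratios below 2 implies polynomially superlinear hardness of All-Nodes $k$-Cycle. In the other direction, Theorem 2 derives such a bound from any exponent above 3/2.

## 5. Open problems

For a fixed ratio $2-\varepsilon$, our bounds place the optimal exponent in $[4/3,\,4/3+\varepsilon]$. They do not decide whether 4/3 is attained at some fixed ratio, such as 7/4. The tradeoff for undirected graphs, between [CGR16] and [DLV21], also remains open.
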